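\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\wW}{\mathcal{W}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sX}{\mathsf{X}}
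\newcommand{\sg}{\mathsf{g}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\d}{\partial}

\title{Hairer--Quastel universality for KPZ -- general noises and general smoothing mechanisms, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that weakly asymmetric continuous growth models on the circle converge, in a moving frame, to the KPZ equation. The noise can be any normalised stationary field with finite moments and a finite range of dependence. The smoothing mechanism can be any elliptic Fourier multiplier of order larger than one which is diffusive at large scales, and the nonlinearity any locally Lipschitz function with polynomially growing derivative. No symmetry is assumed. This establishes simultaneously four extensions predicted by Hairer and Quastel. For $\cC^{2+}$ nonlinearities the dependence of the noise may decay polynomially, which covers the Poisson noise of Kong, Wang and Xu.

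The proof uses neither Malliavin calculus nor an invariant measure. We show that, over a short macroscopic time, the Cole--Hopf transform of the flow is close to a positive linear operator. The regularity which the nonlinearity lacks is supplied by the noise lying in the tails of the heat kernel.
\end{abstract}

\tableofcontents

\section{Introduction}

We are concerned with the scaling limit of the interface model
\begin{equation}\label{e:micro}
\d_t\widetilde h=\lL\widetilde h+\sqrt\eps\,F(\d_x\widetilde h)+\widetilde\xi,\qquad (t,x)\in\RR^+\times\TT_\eps,
\end{equation}
where $\TT_\eps$ is the circle of length $1/\eps$. The operator $\lL$ smooths the interface, $F$ gives the growth rate as a function of the slope, and $\widetilde\xi$ is a stationary random field. We show that the limit is the KPZ equation, without requiring the law of $\widetilde\xi$ to have any particular form.

\subsection{Motivation}

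For $a\ne0$, the solution to the KPZ$(a)$ equation
\[
\d_th=\d_x^2h+a(\d_xh)^2+\dot W,\qquad (t,x)\in\RR^+\times\TT,
\]
with space-time white noise $\dot W$, is $a^{-1}\log\mathcal Z$, where $\mathcal Z$ is the It\^o solution to $\d_t\mathcal Z=\d_x^2\mathcal Z+a\mathcal Z\dot W$ (\cite{BG}). For $a=0$ the equation is linear. Hairer and Quastel \cite{HQ} derived it from \eqref{e:micro} when $\lL=\d_x^2$, $F$ is an even polynomial and $\widetilde\xi$ is Gaussian and reflection symmetric. In \cite[Section~1.3]{HQ} they predicted the same limit for
\begin{enumerate}
\item locally Lipschitz $F$ with a growth condition;
\item arbitrary stationary noises with enough integrability and mixing;
\item general pseudo-differential operators $\lL$;
\item models without reflection symmetry, seen in a frame of diverging speed.
\end{enumerate}

Several parts of this programme have been carried out. Hairer and Shen \cite{HS} treated general noises of finite range, with $F$ quadratic and $\lL=\d_x^2$. Duch's flow equation approach \cite{Du} also allows general noises, for polynomial nonlinearities. For Gaussian noise, Hairer and Xu \cite{HX} reached sufficiently smooth even $F$, and Kong and Zhao \cite{KZ} lowered the regularity to $\cC^{2+}$. Lipschitz $F$ is covered in \cite{GP,Ya}, for a variant of the model with Gaussian noise, white in time, and an explicit invariant measure. The invariance principle of \cite{AC} concerns the different regime in which the noise is weak.

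The closest result is that of Kong, Wang and Xu \cite{KWX}. They take $F$ even and of class $\cC^{2+}$, $\lL$ an even polynomial in $\d_x$, and $\widetilde\xi$ a symmetric smearing of a Poisson point process. Their stochastic estimates rest on the spectral gap inequality of that process, and they point out the restriction on the noise and on $\lL$ as limitations. To our knowledge, \eqref{e:micro} with non-polynomial $F$ has not been treated for any noise lacking a Malliavin calculus.

\subsection{Main result}

Let $\lL$ be the Fourier multiplier given by $\lL e^{ikx}=-\qQ(k)e^{ikx}$.

\begin{assumption}\label{as:Q}
The function $\qQ:\RR\to\mathbb C$ is smooth, $\qQ(-k)=\overline{\qQ(k)}$, $\qQ(k)=k^2+O(|k|^3)$ near $0$, and $\operatorname{Re}\qQ(k)>0$ for $k\neq0$. For some $m>1$, we have $\operatorname{Re}\qQ(k)\gtrsim|k|^m$ and $|\qQ^{(j)}(k)|\lesssim_j|k|^{m-j}$ for $|k|\ge1$ and $j\ge0$.
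\end{assumption}

\begin{assumption}\label{as:F}
$F$ is locally Lipschitz and $F'$ grows at most polynomially. We fix $M\ge2$ such that $|F(u)|\lesssim1+|u|^M$.
\end{assumption}

\begin{assumption}\label{as:xi}
For each $\eps$ there are $\sigma$-algebras $\fF(U)$, increasing in $U\subset\RR\times\TT_\eps$, such that $\fF(U)$ and $\fF(V)$ are independent once $\operatorname{dist}(U,V)$ exceeds a fixed constant. There are jointly stationary, centred, measurable fields $\widetilde\xi$ and $\widetilde\xi_\nu$, $1\le\nu\le1/\eps$, with the following properties.
\begin{enumerate}
\item[(i)] $\widetilde\xi_\nu(t,x)$ is measurable with respect to $\fF([t-\nu^2,t+\nu^2]\times[x-\nu,x+\nu])$.
\item[(ii)] For some $\gamma>2$ and all $p<\infty$, we have $\|\widetilde\xi(0)\|_{L^p}\le C_p$ and $\|\widetilde\xi(0)-\widetilde\xi_\nu(0)\|_{L^p}\le C_p\nu^{-\gamma}$, uniformly in $\eps$.
\item[(iii)] $\lim_{\nu\to\infty}\limsup_{\eps\to0}\big|\int\EE[\widetilde\xi_\nu(0)\widetilde\xi_\nu(z)]\,dz-1\big|=0$.
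\item[(iv)] As $\eps\to0$, the periodic extension of $\widetilde\xi$ converges in law to a random distribution $\bar\xi$ on $\RR^2$.
\end{enumerate}
\end{assumption}

We say that the noise has \emph{finite range} if one can take $\widetilde\xi_\nu=\widetilde\xi$ for all $\nu$. Let $G$ be the spatial derivative of the Green's function of $\d_t-\lL$ on $\RR^2$, and set
\[
\bar\Psi=(G*\bar\xi)(0),\qquad \bar F(u)=\EE F(\bar\Psi+u).
\]
These are well defined, and in both cases below $\bar F\in\cC^2$, by Proposition~\ref{p:coupling}. We write $\cC^\eta$ for the closure of the smooth functions on $\TT=\RR/\mathbb Z$ in the $\eta$-H\"older norm.

\begin{thm}\label{t:main}
Let Assumptions~\ref{as:Q}--\ref{as:xi} hold, together with at least one of the following:
\begin{enumerate}
\item[(A)] the noise has finite range;
\item[(B)] $F\in\cC^2$, and for some $\beta\in(0,1]$ the $\beta$-H\"older norm of $F''$ on $[-n,n]$ grows at most polynomially in $n$.
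\end{enumerate}
Let $\eta\in(0,\frac12)$ and $b\in(0,1]$ satisfy
\begin{equation}\label{e:b}
b\eta>(M-2)\big(b(1-\eta)-\tfrac12\big).
\end{equation}
Let $f_\eps\to f$ in $\cC^\eta$ with $\|f_\eps'\|_\infty\lesssim\eps^{-b(1-\eta)}$, and let $\widetilde h$ solve \eqref{e:micro} with $\widetilde h(0,x)=\eps^{-1/2}f_\eps(\eps x)$. Fix $T>0$. Then $\widetilde h$ exists up to time $T/\eps^2$ with probability tending to one. There are constants
\[
v_\eps=\eps^{-1/2}\big(\bar F'(0)+o(1)\big),\qquad C_\eps=\eps^{-1}\big(\bar F(0)+o(1)\big),
\]
not depending on $f_\eps$, such that
\[
h_\eps(t,x)=\sqrt\eps\,\widetilde h\big(t/\eps^2,(x-v_\eps t)/\eps\big)-C_\eps t
\]
converges in law in $C([0,T],\cC^\eta)$ to the solution to KPZ$(a)$ started from $f$, where $a=\frac12\bar F''(0)$.

If $F$ and $\qQ$ are even and the joint law of $\widetilde\xi$ and the $\widetilde\xi_\nu$ is invariant under $x\mapsto-x$ (the \emph{symmetric case}), one can take $v_\eps=0$.
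\end{thm}

\begin{proof}
Proposition~\ref{p:step} approximates one time step of the flow by a map which is linear in the Cole--Hopf variable. By Proposition~\ref{p:scheme}, the iterates of these maps converge to KPZ$(a)$, with $a$ identified in Proposition~\ref{p:coupling}. Section~\ref{s:end} adds up the errors and completes the proof.
\end{proof}

\begin{rmk}
Case (A) combines the four predictions above. For instance, the noise may consist of independent signs on the cells of a randomly shifted unit grid, with $F(u)=u^3+\max(u,0)$, and with $\lL=\d_x^2+\d_x^3-\d_x^4$ or $\qQ(k)=k^2(1+k^2)^{-1/4}$. We do not assume that $\bar\Psi$ has a density; we prove it.
\end{rmk}

\begin{rmk}
Case (B) contains all the models of \cite{KWX}. Their noise is a compensated Poisson process convolved with the periodisation of a function $\theta$, with $|\theta(z)|\lesssim(1+|z|)^{-4-\delta_0}$ in the parabolic metric. Cutting this kernel off at scale $\nu$ defines $\widetilde\xi_\nu$, and the moment inequality for Poisson integrals gives (ii) with $\gamma=\frac52$.

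Condition \eqref{e:b} says that the nonlinearity is weak at time $0$. It allows every $\eta\in(0,\frac12)$ if $M=2$ or $b\le\frac12$. For $b=1$ it reads $\eta>\frac12-\frac1{2(M-1)}$. This contains the range in \cite{HQ}, and for $M\le6$ the range $\eta>\frac12-\frac1{M+4}$ stated in \cite{KWX}. For $M>6$, we reach the lower part of the latter range only with $b<1$. Unlike those papers, we do not consider H\"older norms in time. We also leave open the case where $F$ is merely Lipschitz and the noise has infinite range.
\end{rmk}

We now describe the method. The difference of two solutions driven by the same noise solves a linear equation, whose drift $B$ is an average of $F'$ over the segment joining the two slopes. This equation is exactly critical for Young integration in time. On a macroscopic time interval of length $\eps^{2\kappa}$ the resulting logarithms do no harm, so it is enough to understand time averages of $B$ and of a few short range products. Since a solution started from a flat profile only depends on recent noise, comparing such solutions with each other yields a priori bounds by independence. The same averages show that the difference between a general solution and a flat one nearly solves an equation with a quadratic nonlinearity. The Cole--Hopf transform then turns the model into a product of independent positive operators, similar to the polymers of \cite{AKQ}.

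In case (A) the function $F'$ is only measurable. To average its component at frequency $\lambda$, we use the noise in a box located in the recent past, but so far out in space that $|G|\asymp1/\lambda$ there. This box shifts the slope by many small, almost independent amounts, which randomises the phase whatever the law of the noise.

Several ingredients have precedents. That variations are better behaved than the objects themselves underlies the spectral gap method \cite{LOTT,HSt}. The splitting of $F$ into a regular part and a remainder is taken from \cite{HX}, and conditioning with a time lag is familiar from stochastic sewing \cite{Le}. Flat restarts and first variations also appear in the recent work \cite{LDD} on the two-dimensional equation with Gaussian noise and convex $F$.

\subsection*{Notations}

We set $\delta=\sqrt\eps$, take $\eps$ small, and use microscopic variables until Section~\ref{s:conv}. For $z=(t,x)$ let $|z|=|t|^{1/2}+|x|$. A \emph{box of size $\ell$} is a translate of $[0,\ell^2]\times[0,\ell]$. We write $[\,\cdot\,]_\alpha$ for the H\"older seminorm and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, with $2\le p<\infty$ arbitrary. For a time interval $J$,
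\[
\av{f}_J=\frac1{|J|}\int_Jf(t,x)\,dt.
\]
The constants $c,C>0$ change from line to line. As exponents, they depend only on the parameters in Theorem~\ref{t:main} and its assumptions. Scales and frequencies defined as powers of $\eps$ are rounded to powers of $2$.

Following \cite{EKY}, we write $Y\prec Y'$ or $Y=O_\prec(Y')$ if, for every $\sigma>0$, we have $|Y|\le\eps^{-\sigma}Y'$ with \emph{overwhelming probability}, meaning probability $1-O(\eps^n)$ for all $n$. Equivalently, $\eps^{-\sigma}$ can be replaced by one deterministic $\Lambda=\eps^{-o(1)}$. We use two standard facts without comment. First, for variables whose $L^p$ norms are all bounded by a fixed power of $1/\eps$, a bound $\prec$ by a power of $\eps$ is equivalent to the corresponding bounds in all $L^p$. It therefore passes to conditional expectations. Second, the fields we estimate uniformly have H\"older norms polynomial in $1/\eps$, by Lemma~\ref{l:kernel} and Kolmogorov's criterion. A union bound over a fine grid thus makes a pointwise bound $\prec$ hold simultaneously for all points and intervals with $|t|\lesssim\eps^{-2}$, and for polynomially many solutions.

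\subsection*{Structure of the article}

Section~\ref{s:linear} contains the deterministic estimates. Section~\ref{s:noise} treats the free field and the coupling constant. In Section~\ref{s:average} we compute time averages of the drift $B$. Section~\ref{s:short} studies the flow on one time step, and Section~\ref{s:conv} passes to the limit.

\section{The linear equation}\label{s:linear}

\subsection{Integration kernel}

Let $P_t$ and $p_t$ be the kernels of $e^{t\lL}$ and $e^{t\d_x^2}$ on $\RR$, extended by zero to $t<0$. They act on periodic functions by convolution. Put $G=\d_xP$ and $g=\d_xp$. For a kernel $K$ let $K^\nu=K\mathbf 1_{t\le\nu^2}$ and $K^{>\nu}=K-K^\nu$. Space-time convolution is denoted by $*$. When we work on an interval starting at $s$, we write $K\star f=K*(\mathbf 1_{t>s}f)$.

\begin{lem}\label{l:kernel}
For all $j,k,n\ge0$,
\begin{equation}\label{e:kernel}
\int_\RR\Big(1+\frac{|x|}{\sqrt{1+t}}\Big)^n|\d_t^j\d_x^kP_t(x)|\,dx\lesssim
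\begin{cases}t^{-j-k/m},&t\le1,\\ t^{-j-k/2},&t\ge1.\end{cases}
\end{equation}
For $t\ge1$, the bound for $P-p$ is better by a factor $t^{-1/2}$. For fixed $\sigma>0$, $t\ge\eps^{-\sigma}$ and $|x|\le\sqrt t\,|\log\eps|$,
\begin{equation}\label{e:tail}
|\d_t^j\d_x^k(P_t-p_t)(x)|\le t^{-j-k/2-1/4}p_t(x)+O(\eps^\infty).
\end{equation}
\end{lem}

\begin{proof}
Let $t\ge1$. We have $\operatorname{Re}\qQ(\omega)\gtrsim\min(\omega^2,|\omega|)$, so $\exp(-t\qQ(\omega/\sqrt t))$ is $O(t^{-\infty})$ on $|\omega|\ge t^{1/8}$ in every Schwartz seminorm. Taylor's formula on $|\omega|\le t^{1/8}$ then gives
\[
e^{-t\qQ(\omega/\sqrt t)}=e^{-\omega^2}\Big(1+\sum_{0<i<n}t^{-i/2}q_i(\omega)\Big)+O(t^{-n/2})
\]
in Schwartz space, with polynomials $q_i$. The factor $(-t\qQ(\omega/\sqrt t))^j(i\omega)^k$ is expanded likewise. Fourier inversion proves the claims for $t\ge1$, since in \eqref{e:tail} the polynomials only cost powers of $|\log\eps|$.

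For $t\le1$ use a dyadic partition of unity in frequency. After integration by parts, the piece at frequency $\lambda\ge1$ contributes $O(\lambda^{mj+k}e^{-ct\lambda^m})$. These bounds sum to \eqref{e:kernel} unless $j=k=0$. In that case, write $e^{-t\qQ}=1+(e^{-t\qQ}-1)$ for $\lambda\le t^{-1/m}$. The first term contributes $O(1)$ in total, and the second $O(t\lambda^m)$ for each $\lambda$.
\end{proof}

In particular $\|G_t\|_{L^1}$ is integrable at $0$, so \eqref{e:micro} has a unique mild solution for as long as its slope stays bounded. Supremum bounds on the kernels follow from $\|f\|_\infty\le\|f'\|_{L^1}$. For example,
\begin{equation}\label{e:strip}
\int_0^{\eps^{-2}}\int_{|x|\le d}|G_t(x)|\,dx\,dt\lesssim d^{\,c}|\log\eps|,\qquad d\le1.
\end{equation}
For $t\ge\eps^{-2}$, the periodisation of $G_t$ is $O(\eps^2e^{-c\eps^2t})$, as one sees from its Fourier series.

\subsection{Young integration in time}

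Fix an interval $I=[s,s']$ with $|I|\le\eps^{-2}$, and let $\tau=\tau(t)=(1+t-s)^{1/2}$. For bounded functions on $I\times\TT_\eps$, let $\|f\|_{-,\alpha}$ and $\|y\|_{+,\alpha}$ be the least constants such that
\begin{align*}
|f(z)|&\le\|f\|_{-,\alpha}\,\tau^{\frac12-\alpha},&
\Big|\int_t^{t'}f(\cdot,x)\Big|&\le\|f\|_{-,\alpha}\,\tau^{\frac12-\alpha}(t'-t)^{\frac34},\\
|y(z)|&\le\|y\|_{+,\alpha}\,\tau^{-\alpha},&
|y(z)-y(z')|&\le\|y\|_{+,\alpha}\,\tau^{-\frac12-\alpha}(1+|z-z'|)^{\frac12},
\end{align*}
whenever $z=(t,x)$ and $z'=(t',x')$ satisfy $t\le t'$ and $|z-z'|\le\tau(t)$. By \eqref{e:kernel}, if $[f]_\eta+\|f'\|_\infty\le1$, then
\begin{equation}\label{e:data}
\|P_{t-s}f'\|_{+,1-\eta}\lesssim1,\qquad|P_{t-s}f-f|\lesssim\tau^\eta.
\end{equation}
The next lemma is the critical case of Young's inequality \cite{Yo}.

\begin{lem}\label{l:young}
Let $|J|\ge1$. Suppose that $|f|\le1$, and that $|\int_{J'}f|\le|J'|^{3/4}$ and $\operatorname{osc}_{J'}y\le|J'|^{1/4}$ for all intervals $J'\subset J$ with $|J'|\ge1$. Then
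\[
\Big|\int_Jfy-y(\inf J)\int_Jf\Big|\lesssim|J|\log(2+|J|).
\]
\end{lem}

\begin{proof}
Bisect $J$ repeatedly, and consider the sums $\sum_{J'}y(\inf J')\int_{J'}f$. Each bisection changes the sum by $O(|J|)$. Once the lengths lie in $[1,2)$, the sum differs from $\int_Jfy$ by $O(|J|)$.
\end{proof}

\begin{lem}\label{l:schauder}
We have $\|fy\|_{-,\alpha+\alpha'}\lesssim|\log\eps|\,\|f\|_{-,\alpha}\|y\|_{+,\alpha'}$. For $\alpha<2$,
\[
\|G\star f\|_{+,\alpha-1}\lesssim\|f\|_{-,\alpha},\qquad|P\star f|\lesssim\tau^{2-\alpha}\|f\|_{-,\alpha}.
\]
For $\alpha=\frac12$, the bound for $G$ also holds for $G^\nu$ and $G^{>\nu}$, uniformly in $\nu$.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{l:young}. For the second, let $\|f\|_{-,\alpha}=1$. Split $[s,t]$ into intervals $J$ whose length $\nu^2$ is comparable to one plus their distance to $\{s,t\}$. On the interval adjacent to $t$, use the supremum bound on $f$. On the others, integration by parts in time bounds the contribution to $K\star f(t)$ by
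\begin{equation}\label{e:parts}
\sup_{t'\in J}\big(\|K_{t-t'}\|_{L^1}+|J|\,\|\d_tK_{t-t'}\|_{L^1}\big)\,\sup_{J'\subset J}\Big\|\int_{J'}f\Big\|_\infty.
\end{equation}
For $K=G$ this is $O(\tau^{1/2-\alpha}\nu^{1/2})$ in the half of $[s,t]$ next to $t$, and $O(\tau^{-1}\nu^{2-\alpha})$ in the other half. Both sum to $O(\tau^{1-\alpha})$. The case $K=P$ is the same.

For an increment of size $d\in[1,\tau]$, use the same bounds at times within $4d^2$ of $t$. At earlier times $t'$, the increment of the kernel gains a factor $d/\sqrt{t-t'}$. The total is $O(\tau^{1/2-\alpha}d^{1/2})$.

Finally, $\|y\|_{+,-1/2}$ is comparable to $\sup|y(z)-y(z')|/(1+|z-z'|)^{1/2}$ over all pairs, once $y$ is extended by zero to $t<s$. The last claim thus follows from $(G^{>\nu}\star f)(t)=P_{\nu^2}(G\star f)(t-\nu^2)$.
\end{proof}

\begin{cor}\label{c:linear}
Let $\alpha<1$, and let $y$ be a bounded solution to $y=y_0+G\star(\mathsf by)$. If $\mathfrak g=|\log\eps|\,\|\mathsf b\|_{-,1}$ is small enough, then $\|y\|_{+,\alpha}\le2\|y_0\|_{+,\alpha}$ and
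\[
\|y-y_0\|_{+,\alpha}+\sup\tau^{\alpha-1}|P\star(\mathsf by)|\lesssim\mathfrak g\,\|y_0\|_{+,\alpha}.
\]
\end{cor}

\begin{proof}
By Lemma~\ref{l:schauder} the left hand side is $O(\mathfrak g\|y\|_{+,\alpha})$, and $\|y\|_{+,\alpha}$ is finite.
\end{proof}

All these statements hold for $p$ and $g$ too, since $\lL=\d_x^2$ is allowed.

\section{The noise and the free field}\label{s:noise}

\subsection{The moving frame and first bounds}

Let $v$ range over a bounded set. The function $\widetilde h(t,x-\delta vt)$ solves \eqref{e:micro} with nonlinearity $F(u)-vu$ and noise $\xi(t,x)=\widetilde\xi(t,x-\delta vt)$. We transport the $\sigma$-algebras by the same shear, keeping the name $\fF(U)$, and set $\xi_\nu(t,x)=\widetilde\xi_{\nu^{3/4}}(t,x-\delta vt)$ for $\nu\le1/\eps$. Since $\delta\nu^{3/2}\le\nu$, this variable is measurable with respect to $\fF([t-\nu^2,t+\nu^2]\times[x-C\nu,x+C\nu])$. Property (iii) is preserved, and
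\begin{equation}\label{e:xinu}
\|\xi(z)-\xi_\nu(z)\|_p\lesssim\nu^{-\frac32-\gamma_0},\qquad\gamma_0=\tfrac34\gamma-\tfrac32>0.
\end{equation}
We fix $\nu_*=\eps^{-1+c}$ such that $\nu_*^{-3/2-\gamma_0}\le\eps^c\delta^3$.

If centred variables $Y_i$ can be divided into a bounded number of families, each consisting of independent variables, then the Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{e:MZ}
\Big\|\sum Y_i\Big\|_p\lesssim\Big(\sum\|Y_i\|_p^2\Big)^{1/2}.
\end{equation}

\begin{lem}\label{l:L2}
If $\varphi$ is supported in a time interval of length $\eps^{-2}$, then $\|\int\varphi\xi\|_p\lesssim\|\varphi\|_{L^2}$ and $\|\int\varphi(\xi-\xi_\nu)\|_p\lesssim\nu^{-\gamma_0}\|\varphi\|_{L^2}$.
\end{lem}

\begin{proof}
Apply \eqref{e:MZ} to the integrals of $\varphi(\xi_{2\nu}-\xi_\nu)$ over boxes of size $\nu$. With Cauchy--Schwarz on each box, this gives the bound $\nu^{-\gamma_0}\|\varphi\|_{L^2}$. The field $\xi_1$ is treated in the same way. For $\xi-\xi_{1/\eps}$ use \eqref{e:xinu} and $\|\varphi\|_{L^1}\le\eps^{-3/2}\|\varphi\|_{L^2}$. Then sum over dyadic scales.
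\end{proof}

We also have trivially $\|\int\varphi\xi\|_p\lesssim\|\varphi\|_{L^1}$. Let $\Psi=G*\xi$ be the stationary free field. On an interval starting at $s$, let $X=P\star\xi$ or $X=P\star\xi_\nu$. We estimate the kernels in $L^1$ for times below $1$, and in $L^2$ otherwise. Lemma~\ref{l:kernel} then gives $\|G^{>\nu}*\xi\|_p\lesssim\nu^{-1/2}$ and
\begin{equation}\label{e:free}
\begin{gathered}
|\Psi|+|\d_xX|+[X(t)]_{1/2}\prec1,\qquad X\prec\tau^{1/2},\\
\d_t^j\d_x^kP_{t-s}\Psi(s)\prec\tau^{-\frac12-2j-k}\quad(t\ge s+1).
\end{gathered}
\end{equation}
In particular $\|P_{t-s}\Psi(s)\|_{+,1/2}\prec1$. Using only $L^1$ norms and \eqref{e:xinu},
\begin{equation}\label{e:noisediff}
\|G\star(\xi-\xi_\nu)\|_{+,-1}+\sup\tau^{-2}|P\star(\xi-\xi_\nu)|\prec\nu^{-\frac32-\gamma_0}.
\end{equation}

\begin{lem}\label{l:erg}
Let $1\le|J|\le\eps^{-2}$, $1\le\mu\le1/\eps$ and $\beta\in(0,1]$. Let $k_1,k_2$ be bounded by $1$, with $[k_i]_\beta\le1$.
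\begin{enumerate}
\item[(a)] For $V=k_1(\Psi)$, we have $\av V_J-\EE V\prec|J|^{-\beta/4}$. Also $\av\Psi_J\prec|J|^{-1/4}$.
\item[(b)] For $V=k_1(\Psi)\,K*k_2(\Psi)$ with $K\in\{G^\mu,g^\mu\}$, we have $\av V_J-\EE V\prec\mu^2|J|^{-\beta/4}$.
\item[(c)] For $V=k(\Psi)$ with $k'=k_1$ and $\EE k_1(\Psi)=0$, we have $\av V_J-\EE V\prec|J|^{-1/4-c}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\|V\|_p\lesssim1$ and that there are stationary fields $V_\nu$, depending only on times within $C\nu^2$, such that $\|\av{V-V_\nu}_{J'}\|_p\lesssim\nu^{-\alpha}$ for $|J'|\ge\nu^2$, where $0<\alpha<1$. By \eqref{e:MZ}, the centred average of $V_{2\nu}-V_\nu$ over $J$ is $O(\nu^{1-\alpha}|J|^{-1/2})$ in $L^p$. Summing over dyadic $\nu\lesssim|J|^{1/2}$ gives $\|\av V_J-\EE V\|_p\lesssim|J|^{-\alpha/2}$.

Define $V_\nu$ by replacing $\Psi$ with $\Psi_\nu=G^\nu*\xi_\nu$, for which $\|\Psi-\Psi_\nu\|_p\lesssim\nu^{-1/2}$. This proves (a). It also proves (b), where we take $V_\nu=0$ for $\nu\le\mu$ and use $\|K\|_{L^1}\lesssim\mu$.

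In (c) we may assume $k(0)=0$. Then
\[
V-V_\nu=k_1(\Psi)\,G^{>\nu}*\xi+O_{L^p}(\nu^{-1/2-c}).
\]
Over a time interval of length $\nu^{1/4}$, the factor $G^{>\nu}*\xi$ changes by $O_{L^p}(\nu^{-3/4})$. The average of $k_1(\Psi)$ over such an interval is $O_{L^p}(\nu^{-\beta/16})$. We can therefore take $\alpha=\frac12+c$.
\end{proof}

\subsection{A bound on characteristic functions}

The following use of Bernstein's blocks takes the place of Malliavin's integration by parts.

\begin{lem}\label{l:char}
In case (A) there is $q_0\in(0,1)$ with the following property. Let $\bB$ be a box of size $\ell\le1/\eps$. Let $\varphi$ be real, with $|\varphi-q|\le q_0|q|$ on $\bB$ for a constant $|q|\le q_0$. If $|Y|\le1$ and $Y$ is a function of the noise outside $\bB$, then
\[
\Big|\EE\Big[Y\exp\Big(i\int_\bB\varphi\xi\Big)\Big]\Big|\le2e^{-cq^2\ell^3}.
\]
\end{lem}

\begin{proof}
We may assume that $q^2\ell^3$ is large. Define $n$ by $q^2n^3=c_0$, where $c_0$ is a small constant. Then $n$ is large if $q_0$ is small. Place in $\bB$ at least $c(\ell/n)^3$ boxes of size $n$. Surround each by a collar whose width is the range of dependence, and keep the collars further apart than that range.

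Let $S_j$ and $S_j'$ be the integrals of $\varphi\xi$ over the $j$th box and its collar. By (iii) and Lemma~\ref{l:L2}, for $q_0$ small,
\[
\EE S_j^2\ge c_0/2,\qquad\EE|S_j|^3\lesssim c_0^{3/2},\qquad\EE|S_j'|\lesssim(c_0/n)^{1/2}.
\]
Choosing first $c_0$ and then $q_0$, we get $|\EE e^{iS_j}|\le1-c_0/8$ and $\EE|S_j'|\le c_0/16$.

Expand the product of the factors $e^{iS_j}+e^{iS_j}(e^{iS_j'}-1)$. Whenever the first summand is chosen, it is independent of all the other factors in the expectation. The $S_j'$ are mutually independent. So the expectation is at most $\prod_j(|\EE e^{iS_j}|+\EE|S_j'|)\le\prod_j(1-c_0/16)$.
\end{proof}

\subsection{The coupling constant}

Fix a smooth even $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $S_\lambda$ be the Fourier multiplier on $\RR$ with symbol $\chi(\cdot/\lambda)$. In case (A) we put $F_\lambda=S_\lambda F$ and $\beta=1$. In case (B) we put $F_\lambda=F$ for all $\lambda$.

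\begin{prop}\label{p:coupling}
The limit $\bar\Psi=\lim_{\nu\to\infty}(G^\nu*\bar\xi)(0)$ exists in $L^p$. In case (A) it has a density in Schwartz space. One can choose $v=\bar F'(0)+o(1)$, equal to $0$ in the symmetric case, and $a_\eps=\frac12\bar F''(0)+o(1)$, such that for each $\sigma>0$ and $\eps^{-\sigma}\le\lambda\le\eps^{-1}$,
\begin{equation}\label{e:tune}
\EE F_\lambda'(\Psi)=v+O(\eps^\infty),\qquad\EE F_\lambda''(\Psi)=2a_\eps+O(\eps^\infty).
\end{equation}
Moreover $\EE F(\Psi)\to\bar F(0)$.
\end{prop}

\begin{proof}
Approximate $G^\nu$ in $L^1$ by test functions, and recall that $\|G^{>\nu}*\xi\|_p\lesssim\nu^{-1/2}$. Assumption (iv) then shows that $\bar\Psi$ exists, and that $\Psi(0)\to\bar\Psi$ in law with bounded moments, uniformly for bounded $v$. We claim that, with the same uniformity,
\begin{equation}\label{e:derivs}
\EE F_{1/\eps}^{(j)}(\Psi)\to\bar F^{(j)}(0),\qquad\EE\big(F_{1/\eps}^{(j)}-F_\lambda^{(j)}\big)(\Psi)=O(\lambda^{-\infty}),\qquad j=1,2.
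\end{equation}
This is clear in case (B). In case (A), let $\psi_\eps(\omega)=\EE e^{i\omega\Psi(0)}$, and let $1\ll|\omega|\le2/\eps$. Put $\rho=|\omega|^{2/3}$. On a box of size $c\rho$ around $(\rho^2,\rho)$, the function $\omega G$ is nearly constant and of order $|\omega|^{-1/3}$. Lemma~\ref{l:char} gives $|\psi_\eps(\omega)|\le2\exp(-c|\omega|^{4/3})$. All derivatives of $\psi_\eps$ are bounded, so by interpolation $\chi(\eps\,\cdot)\psi_\eps$ is bounded in Schwartz space. It therefore converges there to the characteristic function of $\bar\Psi$. Since $F$ is a tempered distribution, \eqref{e:derivs} follows.

For fixed $\eps$, the map $v\mapsto\EE F_{1/\eps}'(\Psi)$ is continuous, because the sheared kernel depends continuously on $v$ in $L^1$. By \eqref{e:derivs} it maps $[\bar F'(0)-1,\bar F'(0)+1]$ into itself. Let $v$ be a fixed point and $a_\eps=\frac12\EE F_{1/\eps}''(\Psi)$. In the symmetric case $0$ is a fixed point.
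\end{proof}

From now on $v$ is fixed, and we write $a$ for $a_\eps$ except when passing to the limit. Choose $1\le\Lambda_0=\eps^{-o(1)}$ such that $|\Psi|+|\d_xX|\le\Lambda_0$ with overwhelming probability. Define the truncated nonlinearity
\[
\Phi(u)=(F(u)-vu)\,\chi(u/8\Lambda_0),
\]
and define $\Phi_\lambda$ in the same way as $F_\lambda$. Then
\[
\|\Phi\|_\infty+\|\Phi'\|_\infty+\|\Phi_\lambda'\|_\infty\prec1,\qquad\|\Phi_\lambda''\|_\infty+[\Phi_\lambda'']_\beta\prec\lambda^2,\qquad\|\Phi-\Phi_\lambda\|_\infty\prec\lambda^{-1}.
\]
The kernel of $S_\lambda$ decays rapidly, so \eqref{e:tune} becomes
\begin{equation}\label{e:tune2}
\EE\Phi_\lambda'(\Psi)=O(\eps^\infty),\qquad\EE\Phi_\lambda''(\Psi)=2a+O(\eps^\infty).
\end{equation}
Until Section~\ref{s:end} we study the globally well-posed equation
\begin{equation}\label{e:trunc}
\d_th=\lL h+\delta\Phi(\d_xh)+\xi.
\end{equation}

\section{Time averages of the drift}\label{s:average}

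By a \emph{solution} we mean a solution to \eqref{e:trunc}, possibly with $\xi$ replaced by some $\xi_\nu$, started at a deterministic time with slope at most $\eps^{-1}$. In case (A) we require it to be adapted to the filtration $(\fF_t)$ generated by $\xi$. We denote its slope by $u$, and set $w=u-\Psi$. For two solutions, define
\[
B=\int_0^1\Phi_{\lambda_1}'\big(\theta u_1+(1-\theta)u_2\big)\,d\theta,\qquad\lambda_1=\eps^{-2},
\]
so that
\begin{equation}\label{e:secant}
\Phi(u_1)-\Phi(u_2)=B\,(u_1-u_2)+O_\prec(\eps^2).
\end{equation}
The aim of this section is the following result.

\begin{prop}\label{p:B}
Let $1\le|J|\le\eps^{-2}$.
\begin{enumerate}
\item[(a)] We have $B\prec1$ and $\av B_J\prec|J|^{-1/4}+\sup_J(|w_1|+|w_2|)$.
\end{enumerate}
There are also $\sigma_0,c\in(0,\frac1{500})$ such that the following holds with $\mu=\eps^{-\sigma_0}$. Let each of the two solutions be driven by $\xi$ or $\xi_{\nu_*}$, and be defined on $J^+=J-[0,\eps^{-1}]$. On the event that $|w_1|+|w_2|\le\delta\eps^{-c}$ on $J^+\times\TT_\eps$:
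\begin{enumerate}
\item[(b)] if $|J|\ge\mu$, then $\av{B-a(u_1+u_2)-\fc_1\delta}_J\prec\eps^c|J|^{-1/4}$;
\item[(c)] if $|J|\ge\eps^{-1/2}$, $K\in\{G^\mu,g^\mu\}$ and $Y,Y'\in\{B,\Psi\}$, then $\av{Y\,K*Y'}_J=\fc_{K,Y,Y'}+O_\prec(\eps^c)$.
\end{enumerate}
The constants $\fc_1$ and $\fc_{K,Y,Y'}$ are deterministic, do not depend on the solutions, and vanish in the symmetric case.
\end{prop}

We will mostly use (a) in the form
\begin{equation}\label{e:Bnorm}
\|\delta B\|_{-,1}\prec\sup\big(\delta\tau^{1/2}+\delta\tau(|w_1|+|w_2|)\big).
\end{equation}

\subsection{High frequencies of the nonlinearity}

In this subsection we are in case (A). No a priori bound on the solutions is needed. Fix $\sigma\in(0,\frac1{100})$, $\rho=\eps^{-\sigma}$ and $z=(t,x)$. The letters $U,U_1,U_2$ denote deterministic convex combinations of slopes of solutions started before time $t-3\rho^2$. Let $\gG_\rho$ be generated by the noise outside the time interval $[t-2\rho^2,t-\rho^2]$. Call $z'=(t',x')$ \emph{generic} if
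\[
0\le t-t'\le\rho^{1/2},\qquad\rho^{-1/4}\le|x-x'|\le\rho^{1/4}.
\]
A function $\psi$ on $\RR$ \emph{has frequency $\lambda$} if $\|\psi\|_\infty+\|\psi\|_{L^1}\prec1$ and its Fourier transform is supported in $\{\lambda/4\le|\omega|\le\lambda\}$. The main example is $\Phi_\lambda'-\Phi_{\lambda/2}'$.

\begin{lem}\label{l:two}
Let $\psi$ have frequency $\lambda\in[\rho^3,\eps^{-2}]$. Let $\|k\|_\infty+\|k\|_{L^1}\prec1$ and $\|k'\|_\infty\le\eps^{-5}$. If $z'$ is generic and $Y$ is $\gG_\rho$-measurable, then the conditional expectations given $\gG_\rho$ of
\[
\psi(U_1(z))\,k(U_2(z')+Y)\qquad\text{and}\qquad k(U_1(z))\,\psi(U_2(z')+Y)
\]
are $O_\prec(\delta\rho^6)$.
\end{lem}

\begin{proof}
Write $k$ as $S_\lambda k$ plus dyadic pieces up to frequency $\eps^{-7}$, with an error $O(\eps^2)$. Renaming $\lambda$, it suffices to treat $\Gamma(U_1(z),U_2(z')+Y)$, where $\rho^3\le\lambda\le\eps^{-7}$,
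\[
|\nabla\Gamma|\prec\lambda,\qquad\|\widehat\Gamma\|_{L^1}\le\eps^{-C},\qquad\operatorname{supp}\widehat\Gamma\subset\{\lambda/4\le\max(|\omega_1|,|\omega_2|)\le\lambda\}.
\]

\emph{Step 1: two boxes in the tails.} Define $x_*>2\rho$ by $\lambda|g_{\rho^2}(x_*)|=q_0/4$. Then $x_*\asymp\rho|\log\eps|^{1/2}$. Put $\vartheta=x_*/(2\rho^2)$, $\ell=\rho^{9/10}$ and
\[
\bB_\pm=z-[\rho^2,\rho^2+\ell^2]\times\big(\pm[x_*,x_*+\ell]\big).
\]
By \eqref{e:tail}, at all points within distance $2\rho^{1/4}$ of $z-\bB_\pm$ we have
\[
\lambda G=\mp\tfrac14q_0(1+o(1)),\qquad\d_xG/G=\mp\vartheta(1+o(1)),\qquad\d_tG/G=O(\rho^{-2}|\log\eps|).
\]
Periodisation only adds $O(\eps^\infty)$. Let $d=\vartheta(x'-x)$, so that $\rho^{-5/4}\le|d|\ll1$. It follows that
\begin{equation}\label{e:ratio}
G(z'-\cdot)=G(z-\cdot)\,\big(1\mp d+o(|d|)\big)\quad\text{on }\bB_\pm.
\end{equation}

\emph{Step 2: removing the noise from the boxes.} Let $\Sigma=G*(\mathbf 1_{\bB_+\cup\bB_-}\xi)$. Given the slope $u$ of a solution, let $u^\circ$ be the slope obtained by restarting from the same profile at time $t-2\rho^2$, with the noise set to zero on $\bB_+\cup\bB_-$. On $[t-2\rho^2,t]$ we have
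\begin{equation}\label{e:remove}
u-u^\circ=\Sigma+\delta G\star(\Phi(u)-\Phi(u^\circ)).
\end{equation}
On this time interval, consider the weight
\[
\wW(t',x')=\min\big\{1,\exp\big(\vartheta^2(t'-t+\rho^2)+\vartheta(|x'-x|-x_*)\big)\big\}.
\]
It is at least $\frac12$ on $\bB_\pm$, and at least $\eps^{C}$ everywhere. If $t'\le t$ and $|x-x'|\le\rho^{1/4}$, then
\begin{equation}\label{e:Wz}
\wW(t',x')\le2\wW(z)=2e^{-x_*^2/4\rho^2}\lesssim\rho^2/\lambda.
\end{equation}

We claim that $|G|\star\wW\lesssim\rho^2\wW$. Up to a remainder of mass $O(\eps^\infty)$, Lemma~\ref{l:kernel} shows that $G_s$ is supported in $|x|\le\rho^{3/4}$ for $s\le\rho$, and that $|G_s|\le p_s$ for $\rho\le s\le2\rho^2$. Since $\int p_s(x)e^{\vartheta|x|}dx\le2e^{\vartheta^2s}$, the main part of $|G|$ has integral $O(\rho^2)$ both against $1$ and against $e^{\vartheta|x|-\vartheta^2s}$. This proves the claim.

Hence $\|\Sigma\|_p\lesssim\rho^2\wW$. Take $L^p$ norms in \eqref{e:remove}, divide by $\wW$, and absorb the last term using $\delta\rho^2\|\Phi'\|_\infty\ll1$. We get
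\begin{equation}\label{e:sens}
|\Sigma|+|u-u^\circ|\prec\rho^2\wW,\qquad u-u^\circ-\Sigma\prec\delta\rho^4\wW.
\end{equation}
By \eqref{e:Wz}, replacing $U_i$ with $U_i^\circ+\Sigma$ inside $\Gamma$ thus costs $O_\prec(\delta\rho^6)$.

\emph{Step 3: Fourier inversion.} The fields $U_i^\circ$ do not depend on the noise in the boxes. In the Fourier mode $(\omega_1,\omega_2)$, that noise enters only through
\[
\exp\Big(i\int_{\bB_+\cup\bB_-}\varphi\xi\Big),\qquad\varphi=\omega_1G(z-\cdot)+\omega_2G(z'-\cdot).
\]
For one of the two signs, $|\omega_1+\omega_2\mp\omega_2d|=|\omega_1+\omega_2|+|\omega_2d|\ge\lambda|d|/8$. On the corresponding box, \eqref{e:ratio} gives $\varphi=q(1+o(1))$ with $c|d|\le|q|\le q_0$. As $q^2\ell^3\gtrsim\rho^{1/5}$, Lemma~\ref{l:char} shows that the conditional expectation of this mode is $O(\eps^\infty)$ in $L^1(\Omega)$. Integrating against $\widehat\Gamma$ completes the proof.
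\end{proof}

For a function of one point we need an error smaller than $\delta$. We obtain it by using two scales.

\begin{lem}\label{l:one}
If $\psi$ has frequency $\lambda\in[\rho^3,\eps^{-2}]$, then $\EE[\psi(U(z))\,|\,\fF_{t-3\rho^2}]\prec\delta\rho^{-c}$.
\end{lem}

\begin{proof}
Carry out Steps 1 and 2 with $\rho$ replaced by $\rho_0=\rho^{c'}$, where $c'<\frac18$ is small. Then $U(z)=U^\circ(z)+\Sigma(z)+\eE$ with $\eE\prec\delta\rho_0^6/\lambda$, and
\[
\psi(U(z))=\psi(U^\circ(z)+\Sigma(z))+\psi'(U(z))\,\eE+O_\prec(\delta^2\rho_0^{12}).
\]
By Step 3 with $\omega_2=0$, the conditional expectation of the first term is $O_\prec(\eps^\infty)$. In \eqref{e:remove}, replace $u^\circ$ by $u-\Sigma$ and $\Phi$ by $\Phi_{\lambda_2}$, where $\lambda_2=\eps^{-4}$. By \eqref{e:sens}, up to $O_\prec(\delta^2\rho_0^8)$, the second term is a convex combination of expressions
\[
\delta\lambda\int_0^1\!\!\int G(z-z')\,\Sigma(z')\,\Big[\lambda^{-1}\psi'(U(z))\,\Phi_{\lambda_2}'\big(u(z')-\theta\Sigma(z')\big)\Big]\,dz'\,d\theta.
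\]
Here $\Sigma$ vanishes before time $t-2\rho_0^2$ and is $\gG_\rho$-measurable.

Lemma~\ref{l:two}, at the original scale $\rho$, applies to the bracket when $z'$ is generic. Such points contribute $O_\prec(\delta\rho_0^6\cdot\delta\rho^6)$ to the conditional expectation. Points with $|x-x'|>\rho^{1/4}$ contribute $O_\prec(\eps^\infty)$. Points with $|x-x'|<\rho^{-1/4}$ contribute $O_\prec(\delta\rho_0^4\rho^{-c})$, by \eqref{e:strip}, \eqref{e:Wz} and \eqref{e:sens}. It remains to take $c'$ small.
\end{proof}

\begin{cor}\label{c:high}
We have
\begin{equation}\label{e:high}
\av{(\Phi_{\lambda_1}'-\Phi_{\rho^3}')(U)}_J\prec\rho|J|^{-1/2}+\delta\rho^{-c}.
\end{equation}
The averages over $t\in J$ of the products in Lemma~\ref{l:two}, with $Y=0$ and $z-z'$ fixed, are $O_\prec(\rho|J|^{-1/2}+\delta\rho^6)$. Here $J$ may begin at the starting time of the solutions.
\end{cor}

\begin{proof}
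Each integrand $V(t)$ is adapted and bounded by $\eps^{-o(1)}$. Along a progression of step $3\rho^2$, the variables $V(t)-\EE[V(t)|\fF_{t-3\rho^2}]$ are martingale differences. By Burkholder's inequality, their integral over $J$ is $O_\prec(\rho|J|^{1/2})$. The same bound holds trivially for the first $3\rho^2$ units of time in $J$. Now apply the two lemmas, summing over $O(|\log\eps|)$ dyadic frequencies.
\end{proof}

\subsection{Proof of Proposition~\ref{p:B}}

Let $\lambda=\rho^3$. In case (B) we have $\Phi_{\lambda_1}=\Phi_\lambda$, so the appeals to Corollary~\ref{c:high} below are void.

(a) By \eqref{e:high}, \eqref{e:tune2} and Lemma~\ref{l:erg}(a) for the Lipschitz function $\Phi_\lambda'$,
\[
\av B_J\prec\rho^6\big(|J|^{-1/4}+\sup\nolimits_J(|w_1|+|w_2|)\big)+\rho|J|^{-1/2}+\delta.
\]
The claim follows because $\delta\le|J|^{-1/4}$ and $\sigma$ is arbitrary.

(b) Let $W\ge\delta$ be the assumed bound on $|w_1|+|w_2|$, and let $k=\Phi_\lambda''-2a$. Up to the high frequencies, which are controlled by \eqref{e:high}, the function $B-a(u_1+u_2)$ equals
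\[
\big(\Phi_\lambda'(\Psi)-2a\Psi\big)+\tfrac12k(\Psi)(w_1+w_2)+O_\prec(\rho^6W^{1+\beta}).
\]
The first term has average $O_\prec(\rho^6|J|^{-1/4-c})$, by \eqref{e:tune2} and Lemma~\ref{l:erg}(c). For the second, Duhamel's formula and \eqref{e:noisediff} give
\[
w_i=\delta G^\mu*\Phi(\Psi)+w_i^>+O_\prec(\delta\mu W),\qquad w_i^>(t)=P_{\mu^2}w_i(t-\mu^2).
\]
For $t'\le t$ we have
\begin{equation}\label{e:slow}
w_i^>(t)-w_i^>(t')=(P_{\mu^2+t-t'}-P_{\mu^2})w_i(t'-\mu^2)+\int_{t'-\mu^2}^{t-\mu^2}G_{t-s}\,\mathfrak f(s)\,ds,
\end{equation}
where $\mathfrak f$ is $\delta\Phi(u_i)$ plus the difference of the noises. So $w_i^>$ varies by $O_\prec(W\mu^{-1/2})$ on time intervals of length $\mu^{1/2}$. On such intervals $k(\Psi)$ has average $O_\prec(\rho^6\mu^{-\beta/8})$.

Set $\fc_1=\EE[k(\Psi)\,G^\mu*\Phi(\Psi)]$ and use Lemma~\ref{l:erg}(b). The average in (b) is then bounded, in the sense of $\prec$, by
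\[
\rho^6\big(|J|^{-\frac14-c}+W^{1+\beta}+\delta\mu W+W\mu^{-\frac\beta8}+\delta\mu^2|J|^{-\frac\beta4}\big)+\rho|J|^{-\frac12}+\delta\rho^{-c}.
\]
Note that $\delta|J|^{-\beta/4}\le\delta^\beta|J|^{-1/4}$. Take $\sigma_0$ small, then $\rho$ a small power of $\mu$, and finally $W/\delta$ a small power of $\rho$. For $|J|\ge\mu$, every term is then at most $\eps^c|J|^{-1/4}$.

(c) Now take $\rho=\mu^5$. Let $k(u)=u\chi(u/8\Lambda_0)$. Replacing any factor $\Psi$ by $k(u_1)$ costs $O_\prec(\mu W)$. By \eqref{e:kernel} and \eqref{e:strip}, the non-generic points $z'$ have mass $O_\prec(\mu^{-c})$ under $|K(z-z')|\,dz'$. At generic points, Corollary~\ref{c:high} lets us replace $\Phi_{\lambda_1}'$ by $\Phi_\lambda'$ in one factor after the other. This costs $O_\prec(\mu\rho|J|^{-1/2}+\mu\delta\rho^6)$. Replacing all slopes by $\Psi$ then costs $O_\prec(\mu\rho^6W)$. By Lemma~\ref{l:erg}(b), the remaining average differs from its expectation by $O_\prec(\rho^{12}\mu^2\eps^{\beta/8})$. All these errors are $O_\prec(\eps^c)$ for small $\sigma_0$.

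In the symmetric case, the law of $\Psi$ is invariant under $\Psi(t,x)\mapsto-\Psi(t,-x)$. Each constant has the form $\EE[k_1(\Psi)K*k_2(\Psi)]$, with $K$ odd in $x$ and $k_1,k_2$ of equal parity. So it vanishes. \qed

\section{The flow on a short time interval}\label{s:short}

Let $r=\eps^\kappa$ and $R=r/\eps$. The exponent $\kappa>0$ is chosen last, and the exponents $c$ of Section~\ref{s:average} do not depend on it. We always assume that it is small enough to have $\delta\le r^2$ and $(\eps\nu_*)^\eta\le r^4$.

\subsection{Solutions with flat initial data}

A \emph{block} is an interval $I=[s,s+4^j]$ with integers $0\le s\lesssim\eps^{-2}$ and $j\ge0$, and with $2^j\le2R$. Its \emph{children} are its four quarters, if $j\ge1$. Its \emph{descendants} are itself, its children, their children, and so on.

Let $\xi^I=\xi_{2^j\wedge\nu_*}$ and $X^I=P\star\xi^I$. Let $H^I$ be the solution on $I$ with noise $\xi^I$ and $H^I(s)=0$. We write $u^I$ for its slope and $w^I=u^I-\Psi$. By \eqref{e:noisediff} and the choice of $\nu_*$,
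\begin{equation}\label{e:xiI}
\|G\star(\xi-\xi^I)\|_{+,1/2}\prec1
\end{equation}
on $I$ and on each of its descendants. Put
\[
N^I[u]=\delta\int_IP_{\sup I-t}\Phi(u(t))\,dt,\qquad N^I=N^I[u^I].
\]
We call a random function on $\TT_\eps$ \emph{local} if, for every $\sigma>0$, its value at $x$ is within $O(\eps^\infty)$ in every $L^p$ of a variable measurable with respect to $\fF(\RR\times[x-\eps^{-\sigma}R,x+\eps^{-\sigma}R])$.

\begin{prop}\label{p:flat}
There is a constant $C_0=\delta(\bar F(0)+o(1))$ such that on every block
\begin{equation}\label{e:flat}
w^I\prec\tau^{-1/2},\qquad\d_x(H^I-X^I)\prec\delta,\qquad H^I-X^I-C_0(t-s)\prec\delta\tau.
\end{equation}
If $|I|=R^2$, then $N^I-\EE N^I$ is the sum of a local function of size $O_\prec(\delta R)$ and a remainder $O_\prec(r^\eta\delta R)$.
\end{prop}

\begin{proof}
Choose $\Lambda=\eps^{-o(1)}$ larger than $|\log\eps|$ and $\|\Phi\|_\infty$. Choose it also so that, with overwhelming probability, it bounds the implicit factors in \eqref{e:free}, \eqref{e:xiI}, \eqref{e:secant} and \eqref{e:Bnorm}, for all pairs of flat solutions.

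\emph{Step 1: comparing two flat solutions.} Let $I'$ be a descendant of $I$ starting at $s'$. Suppose that on $I'$ both $w^I$ and $w^{I'}$ obey
\begin{equation}\label{e:boot}
|w|\le4\Lambda\tau^{-1/2},
\end{equation}
each with its own $\tau$. Then $y=u^I-u^{I'}$ solves $y=y_0+\delta G\star(By)$ on $I'$, where
\[
y_0=P_{t-s'}u^I(s')+G\star(\xi^I-\xi^{I'})+G\star O(\Lambda\delta\eps^2).
\]
Either $s'=s$ and $u^I(s')=0$, or $s'-s\ge|I'|$ and $u^I(s')=\Psi(s')+O(\Lambda|I'|^{-1/4})$. In both cases $\|y_0\|_{+,1/2}\lesssim\Lambda$. Moreover $\|\delta B\|_{-,1}\lesssim\Lambda^2\delta|I'|^{1/4}\lesssim\Lambda^2r^{1/2}$. Corollary~\ref{c:linear} gives
\begin{equation}\label{e:compare}
|N^{I'}[u^I]-N^{I'}|\le\Lambda^5\delta|I'|^{1/2}.
\end{equation}

\emph{Step 2: concentration.} Write $P_{I,I'}=P_{\sup I-\sup I'}$. Let $\Xi^I=N^I$ if $|I|=1$. Otherwise let $\Xi^I=\sum P_{I,I'}(N^{I'}[u^I]-N^{I'})$, summed over the children. Then
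\begin{equation}\label{e:tree}
N^I=\sum_{I'\text{ descendant of }I}P_{I,I'}\,\Xi^{I'}.
\end{equation}
Let $\widehat\Xi^I$ equal $\Xi^I$ if $\|\Xi^I\|_\infty\le\Lambda^6\delta|I|^{1/2}$, and $0$ otherwise. Define $\widehat N^I$ by \eqref{e:tree} with $\widehat\Xi$ in place of $\Xi$.

The function $\widehat\Xi^I$ depends only on times within $|I|$ of $I$. By stationarity its mean is a constant $4^je_j$, with $|e_j|\le\Lambda^6\delta2^{-j}$. Let $C_0=\sum_{2^j\le2R}e_j$. Hoeffding's inequality, applied to each generation separately, shows that with overwhelming probability
\begin{equation}\label{e:conc}
\big|\widehat N^I-C_0|I|\big|\le\Lambda^9\delta|I|^{1/2}\qquad\text{for all blocks }I.
\end{equation}

\emph{Step 3: induction.} On the events above, we show by induction on $|I|$ that \eqref{e:boot} holds for $w^I$ on $I$ and that $\Xi^I=\widehat\Xi^I$. Suppose that \eqref{e:boot} holds up to time $t\in I$. Consider the maximal descendants $I'$ with $\sup I'+|I'|\le t$. There are at most seven of each length, and they cover $[s,t]$ except for a final interval of length at most $2$. For each of them, the induction hypothesis, \eqref{e:compare} and \eqref{e:conc} give
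\[
N^{I'}[u^I]=C_0|I'|+O(\Lambda^9\delta|I'|^{1/2}).
\]
Their contribution to $\delta G\star\Phi(u^I)(t)$ is $G_{t-\sup I'}N^{I'}[u^I]=O(\Lambda^9\delta)$, because $G$ kills constants. Summing,
\[
\d_x(H^I-X^I)=O(\Lambda^{10}\delta),\qquad H^I-X^I-C_0(t-s)=O(\Lambda^9\delta\tau).
\]
Now $w^I=-P_{t-s}\Psi(s)+G\star(\xi^I-\xi)+\d_x(H^I-X^I)$, and $\delta\lesssim r^{1/2}\tau^{-1/2}$. Thus $|w^I(t)|\le3\Lambda\tau^{-1/2}$. By continuity \eqref{e:boot} holds on all of $I$, and then $\Xi^I=\widehat\Xi^I$ by \eqref{e:compare}. This proves \eqref{e:flat}. The asymptotics of $C_0$ follow by taking the expectation of $N^I$ for $|I|=R^2$, and using $\Phi(u^I)=\Phi(\Psi)+O_\prec(\tau^{-1/2})$.

\emph{Step 4: locality.} We claim that every $\Xi^I$ is within $O_\prec(r^\eta\delta|I|^{1/2})$ of a local function of $\xi^I$ and the noises of the children. The last assertion then follows by applying \eqref{e:MZ} to each generation in \eqref{e:tree}, separately for the centred local parts and the centred remainders.

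If $|I|\le r^{-2}$, replace each slope in the definition of $\Xi^I$ by the corresponding $\d_xX$. The result is local by \eqref{e:kernel}, and the error is $O_\prec(\delta^2|I|)$, which suffices.

If $|I|>r^{-2}$, let $I'$ be a child and $y_1=\d_x(X^I-X^{I'})$. By \eqref{e:flat} and Corollary~\ref{c:linear}, $\|y-y_1\|_{+,1/2}\prec r^{1/2}$. So we may replace $\delta P\star(By)$ by $\delta P\star(By_1)$. Next we replace $B$ by
\[
\int_0^1\Phi_{\rho^3}'\big(\theta\,\d_xX^I+(1-\theta)\,\d_xX^{I'}\big)\,d\theta,
\]
which makes the expression local. Changing the argument of $\Phi'_{\rho^3}$ costs $O_\prec(\rho^6\delta^2|I|^{3/4})$. High frequencies occur only in case (A), where $\d_ty_1\prec\tau^{-5/2}$ after the first unit of time, by \eqref{e:free}. Integrating by parts as in \eqref{e:parts} and using \eqref{e:high}, they cost $O_\prec(\delta\rho|I|^{1/4}+\delta^2|I|^{3/4})$. The total error is $O_\prec(\rho^6r^{1/2}\delta|I|^{1/2})$, and we take $\sigma$ so small that $\rho^6r^{1/2}\le r^\eta$.
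\end{proof}

We can now bound the constants of Proposition~\ref{p:B}. Apply that proposition with $u_1=u_2=u^I$ on the last third of a block of length $R^2$. On the second half of the block, $B$ and $\Psi$ have averages $O_\prec(|J|^{-1/4})$ over all $J$. So (b) gives $\fc_1\delta\prec R^{-1/2}$, while Lemmas~\ref{l:young} and~\ref{l:schauder} show that the averages in (c) are $O_\prec(1)$. Thus
\begin{equation}\label{e:constants}
\fc_1\prec r^{-1/2},\qquad\fc_{K,Y,Y'}\prec1.
\end{equation}

\subsection{General initial data}

Let $A=\eps^{\eta-1/2}$, so that $\delta A\tau^\eta=(\eps\tau)^\eta$. Let $h$ be a solution driven by $\xi$ and defined on a block $I$ starting at $s$. The next two propositions hold on the event
\begin{equation}\label{e:hyp}
[h(s)]_\eta+\|\d_xh(s)\|_\infty\le\Lambda A,
\end{equation}
for any given $\Lambda=\eps^{-o(1)}$. We set $D=h-H^I$ and $y=\d_xD$, so that
\begin{equation}\label{e:D}
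\d_tD=\lL D+\delta By+\mathfrak f,\qquad\mathfrak f=\xi-\xi^I+O_\prec(\delta\eps^2).
\end{equation}

\begin{prop}\label{p:general}
We have $\|y\|_{+,1-\eta}\prec A$ and
\[
|D-P_{t-s}h(s)|+\tau\,|\d_x(D-P_{t-s}h(s))|\prec r^{\eta\wedge(\frac12-\eta)}A\tau^\eta.
\]
\end{prop}

\begin{proof}
We have $\tau^{1/2}\lesssim r^{1/2-\eta}A\tau^\eta$. Hence, by \eqref{e:noisediff} and \eqref{e:xiI}, the contribution of $\mathfrak f$ satisfies the claimed bounds. With \eqref{e:data}, we get $\|y_0\|_{+,1-\eta}\le\Lambda'A$ for $y_0=P_{t-s}\d_xh(s)+G\star\mathfrak f$ and some $\Lambda'=\eps^{-o(1)}$.

As long as $|y|\le3\Lambda'A\tau^{\eta-1}$, the bounds \eqref{e:Bnorm} and \eqref{e:flat} give $\|\delta B\|_{-,1}\prec r^\eta$. Corollary~\ref{c:linear} then improves the constant $3$ to $2$. By continuity the bound holds on all of $I$, and the same corollary gives the remaining estimates.
\end{proof}

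\subsection{The Cole--Hopf transform of one step}

Let $\phi(h)=(e^{ah}-1)/a$, read as $\phi(h)=h$ if $a=0$. For a block $I$ of length $R^2$, put $s_1=s+r^{8/\eta}R^2$. Given a constant $\fc$, let $\mM^I$ be the solution operator, from time $s_1$ to time $\sup I$, of
\begin{equation}\label{e:M}
\d_tV=\d_x^2V+\delta(2au^I+\fc\delta)\,\d_xV.
\end{equation}
It is a Markov operator, and it depends only on $\xi^I$ on $I$.

\begin{prop}\label{p:step}
For $\kappa$ small there is a deterministic $\fc\prec r^{-1/2}$, vanishing in the symmetric case, such that
\[
\delta h(\sup I)=\delta H^I(\sup I)+\phi^{-1}\big(\mM^I\phi(\delta h(s))\big)+O_\prec(r^4).
\]
\end{prop}

\begin{proof}
In this proof $Y\preceq Y'$ means $Y\prec r^{-C}Y'$, and $O(\cdot)$ is understood in this sense. The exponents $c$ and $C$ do not depend on $\kappa$. Norms and $\star$ refer to the interval $[s_1,\sup I]$. From time $s_1-2/\eps$ on, Propositions~\ref{p:flat} and~\ref{p:general} give
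\[
|y|+|w|+|w^I|\preceq\delta,\qquad y(z)-y(z')\preceq\delta^2(1+|z-z'|)^{1/2}.
\]
For small $\kappa$, all parts of Proposition~\ref{p:B} therefore apply. In particular $\av B_J\preceq|J|^{-1/4}$, and $\av{By}_J\preceq\delta|J|^{-1/4}$ by Lemma~\ref{l:young}.

Call $f$ \emph{negligible} if $\|f\|_{-,1/2}\preceq\eps^c\delta$. We use three kinds of negligible functions.
\begin{enumerate}
\item[(N1)] Functions of size $O(\eps^c\delta^2)$.
\item[(N2)] Products $fe$ with $\|f\|_{-,1/2}\preceq1$ and $\|e\|_{+,-1/2}\preceq\eps^c\delta^2$. This follows from Lemma~\ref{l:schauder}.
\item[(N3)] The functions $\delta y\,(Y\,K*Y'-\fc_{K,Y,Y'})$. They are $O(\mu\delta^2)$, which suffices on intervals shorter than $\eps^{-1/2}$. Cut longer intervals into pieces of length about $\eps^{-1/2}$. On each piece $y$ varies by $O(\delta^2\eps^{-1/8})$, so the average is $O(\eps^c\delta^2)$ by Proposition~\ref{p:B}(c).
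\end{enumerate}

\emph{Step 1: replacing the drift.} Let $\fc_2$ be the constant which Proposition~\ref{p:B}(c) associates to $(B-2a\Psi)\,G^\mu*B$. Set
\[
E=B-a(u+u^I)-\fc_1\delta,\qquad\widetilde B=a(u+u^I)+(\fc_1+\fc_2)\delta,\qquad f=(B-\widetilde B)y.
\]
Freezing $y$ in Duhamel's formula for \eqref{e:D} gives
\[
y=\delta y\,G^\mu*B+y^>+O(\mu^2\delta^3),\qquad y^>(t)=P_{\mu^2}y(t-\mu^2).
\]
Since $E=B-2a\Psi+O(\delta)$, (N1) and (N3) show that $f-Ey^>$ is negligible.

The function $y^>$ obeys the same bounds as $y$. It also satisfies \eqref{e:slow}, with forcing $\delta By+\mathfrak f$. For $t-t'\le2\mu$, the first term there is $O(\delta^2\mu^{-1/2})$, since its kernel has integral zero. The second is $O(\delta^2\mu^{-1/4})$ by \eqref{e:parts}. Now let $|J|\ge\mu$, and run the proof of Lemma~\ref{l:young} for $Ey^>$, stopping at lengths in $[\mu,2\mu)$. With Proposition~\ref{p:B}(b), we obtain
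\[
\int_JEy^>\preceq\eps^c\delta|J|^{3/4}+\eps^c\delta^2|J|+\mu^{-1/4}\delta^2|J|\preceq\eps^c\delta|J|^{3/4}.
\]
Let $f_1$ be obtained by averaging $f$ over consecutive time intervals with lengths in $[\mu,2\mu)$. We have shown that $f=f_1+f_2$, where $f_1$ is negligible and the time primitive of $f_2$ is $O(\delta\mu^{3/4})$.

\emph{Step 2: replacing the kernel.} Define $\widetilde D$ by
\[
\d_t\widetilde D=\d_x^2\widetilde D+\delta\widetilde By,\qquad\widetilde D(s_1)=D(s_1),
\]
and let $\widetilde y=\d_x\widetilde D$. Then
\[
\widetilde D-D=(p-P)_{t-s_1}D(s_1)+\delta(p-P)\star(By)-\delta p\star f-P\star\mathfrak f.
\]
By Lemma~\ref{l:kernel} and \eqref{e:parts}, the first two terms are $O(\delta)$. The last two are $O(\eps^c/\delta)$, by Step 1 and \eqref{e:noisediff}. So $\delta(\widetilde D-D)\preceq\eps^c$.

For the slopes, we have $\widetilde y-y\preceq\mu\delta^2$ when $t\le s_1+\mu^2$. For later times we split the kernels at time $\mu^2$. The short range parts give
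\[
\delta g^\mu*(\widetilde By)-\delta G^\mu*(By)=\delta yV+O(\mu^2\delta^3),\qquad V=2a\,g^\mu*\Psi-G^\mu*B.
\]
The gain for $P-p$ in Lemma~\ref{l:kernel}, and integration by parts in time, give
\[
|(p-P)_{t-s_1}y(s_1)|+|\delta(g-G)^{>\mu}\star(By)|\preceq\delta^2\mu^{-1/2},\qquad\delta g^{>\mu}\star f_2\preceq\delta^2\mu^{-1/4}.
\]
The two remaining terms, $\delta g^{>\mu}\star f_1$ and $G\star\mathfrak f$, are $O(\eps^c\delta^2)$ in $\|\cdot\|_{+,-1/2}$. Altogether,
\begin{equation}\label{e:ytilde}
\widetilde y-y=\delta yV+e+e',\qquad\|e\|_{+,-1/2}\preceq\eps^c\delta^2,\qquad e'\preceq\mu\delta^2\,\mathbf 1_{t\le s_1+\mu^2}.
\end{equation}
In particular $\widetilde y-y\preceq\eps^c\delta$.

\emph{Step 3: closing the equation.} Since $u=u^I+y$,
\[
\widetilde By=\big(2au^I+(\fc_1+\fc_2)\delta\big)\widetilde y+a\widetilde y^2-(\widetilde B+a\widetilde y)(\widetilde y-y).
\]
Here $\widetilde B+a\widetilde y=2a\Psi+O(\delta)$. Insert \eqref{e:ytilde} into the last product. The term with $e$ is negligible by (N2), and the term with $e'$ by its size and support. Let $\fc_3$ be the constant associated to $2a\Psi V$. By (N1) and (N3), the term with $V$ equals $\fc_3\delta\widetilde y$ up to a negligible function. With $\fc=\fc_1+\fc_2-\fc_3$, we conclude that
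\begin{equation}\label{e:closed}
\d_t\widetilde D=\d_x^2\widetilde D+\delta(2au^I+\fc\delta)\,\widetilde y+\delta a\widetilde y^2+\delta f_3,\qquad f_3\text{ negligible}.
\end{equation}
By \eqref{e:constants}, $\fc\prec r^{-1/2}$.

\emph{Step 4: conclusion.} Let $D^\sharp$ solve \eqref{e:closed} without $f_3$, starting from $D(s_1)$, and let $y^\sharp$ be its slope. Then $\phi(\delta D^\sharp)$ solves \eqref{e:M}. The difference $\widetilde D-D^\sharp$ solves a linear equation with forcing $\delta f_3$ and drift
\[
\mathsf b=\delta\big(2au^I+\fc\delta+a(\widetilde y+y^\sharp)\big).
\]
As long as $|\widetilde y-y^\sharp|\le\delta$, we have $\|\mathsf b\|_{-,1}\prec r^\eta$, by Lemma~\ref{l:erg}(a) and Propositions~\ref{p:flat} and~\ref{p:general}. Corollary~\ref{c:linear} with $\alpha=-\frac12$ then gives $\widetilde y-y^\sharp\preceq\eps^c\delta$ and $\delta(\widetilde D-D^\sharp)\preceq\eps^c$. For small $\kappa$, these bounds extend to the whole interval by continuity, and $\delta(D-D^\sharp)\prec r^4$.

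Finally, $\delta(D(s_1)-h(s))\prec r^4$ by \eqref{e:data}, Proposition~\ref{p:general} and the choice of $s_1$. The map $\phi^{-1}\circ\mM^I\circ\phi$ is monotone and commutes with adding constants. It therefore does not increase uniform distances, and we may replace $D(s_1)$ by $h(s)$.
\end{proof}

\section{Convergence to the KPZ equation}\label{s:conv}

\subsection{A product of independent operators}

Let $t_0$ be an integer, to be fixed in Lemma~\ref{l:layer}. Put
\[
t_n=t_0+n(R^2+4\nu_*^2),\qquad I_n=[t_n,t_n+R^2],\qquad\Delta=\eps^2(R^2+4\nu_*^2)\sim r^2.
\]
We now rescale space to $\TT$. Let $\mM_n$ be the rescaling of $\mM^{I_n}$, and
\[
\sX_n(x)=\delta X^{I_n}(\sup I_n,x/\eps),\qquad\sH_n(x)=\delta\big(H^{I_n}(\sup I_n,x/\eps)-C_0R^2\big)-e_*,
\]
where $e_*$ is a constant. Thanks to the gaps between the blocks, the triples $(\sX_n,\sH_n,\mM_n)$ are independent. They have a common law, which is invariant under translations in space.

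By \eqref{e:free} and \eqref{e:flat}, provided that $e_*\prec r$,
\begin{equation}\label{e:macro}
\sX_n\prec r^{1/2},\qquad[\sX_n]_{1/2}\prec1,\qquad\sH_n-\sX_n\prec r,\qquad\d_x(\sH_n-\sX_n)\prec1.
\end{equation}
The drift in \eqref{e:M} is $O_\prec(r^{1/2})$ in $\|\cdot\|_{-,1}$. Fix a factor $\eps^{-o(1)}$ in these bounds, taken with $e_*=0$. On the event of probability $O(\eps^\infty)$ where one of them fails for the index $n$, we set $\sH_n+e_*$ and the drift equal to zero. This preserves independence and invariance. We then choose $e_*$ such that $\EE\phi(\sH_n)=0$. Since $\EE\sX_n=0$, indeed $e_*\prec r$.

Let $\Delta'=\Delta(1+O(r))$ be the macroscopic duration of \eqref{e:M}. Apply Corollary~\ref{c:linear} with $\alpha=1-\eta$; on the first microscopic unit of time, where the slope need not be bounded, use Gronwall's lemma. For $Z\in\cC^\eta$ this gives
\begin{equation}\label{e:Mexp}
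\begin{gathered}
\|\mM_nZ-p_{\Delta'}Z\|_{\cC^\eta}\prec r^{1/2}[Z]_\eta,\\
\mM_nZ=p_{\Delta'}Z+\mM_n^{(1)}Z+O_\prec(r^{1+\eta}[Z]_\eta),\qquad\mM_n^{(1)}Z\prec r^{\frac12+\eta}[Z]_\eta.
\end{gathered}
\end{equation}
Here $\mM_n^{(1)}Z$ is the first Duhamel iterate, with $u^I$ replaced by $\d_xX^I$. For deterministic $Z$ it is local.

We can write $\mM_nZ(x)$ as the mean of $Z(x+\zeta)$, where $\zeta\in\RR$ is the displacement of a diffusion started at $x$, with the drift of \eqref{e:M} run backwards in time. Following Zvonkin \cite{Zv}, consider the solution $V$ to \eqref{e:M} with initial datum $x$. Corollary~\ref{c:linear} with $\alpha=0$ gives, in macroscopic units, $\d_xV=1+O_\prec(r^{1/2})$ and $V=x+O_\prec(r^{3/2})$. By It\^o's formula, $V$ along the diffusion is a stochastic integral of $\sqrt2\,\d_xV$. Hence
\begin{equation}\label{e:zeta}
\|\zeta-\zeta_0\|_2\prec r^{3/2},
\end{equation}
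where $\zeta_0$ is centred Gaussian with variance $2\Delta'$.

Let $\mathsf s=\EE[e^{a\sH_n(x)}\zeta]$. It satisfies $\mathsf s\prec r^{3/2}$, and it vanishes in the symmetric case. Define
\begin{equation}\label{e:scheme}
\sg_0=f_\eps,\qquad\sg_{n+1}=\sH_n+\phi^{-1}\big(\mM_n\phi(\sg_n)\big).
\end{equation}

\begin{prop}\label{p:scheme}
The linear interpolation of $n\Delta\mapsto\sg_n(\cdot-n\mathsf s)$ converges in law, in $C([0,T],\cC^\eta)$, to the solution to KPZ$(\frac12\bar F''(0))$ started from $f$.
\end{prop}

\begin{proof}
Let $Z_n=\phi(\sg_n)(\cdot-n\mathsf s)$. After translating the $n$th triple by $n\mathsf s$, which does not affect the joint law,
\begin{equation}\label{e:Z}
Z_{n+1}=\big[\mM_nZ_n+\phi(\sH_n)(1+a\mM_nZ_n)\big](\cdot-\mathsf s).
\end{equation}
Write $\mathsf m_n=1+\|Z_n\|_{\cC^\eta}$. By \eqref{e:macro} and \eqref{e:Mexp}, we have surely
\begin{equation}\label{e:onestep}
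\|Z_{n+1}-p_\Delta Z_n\|_{\cC^\eta}\le r^c\,\mathsf m_n.
\end{equation}

\emph{Step 1: the conditional mean.} Given the first $n$ triples, the mean of $Z_{n+1}$ is $\kK Z_n$, where
\[
\kK Z(x)=\EE\big[e^{a\sH_n(x)}Z(x+\zeta-\mathsf s)\big].
\]
By stationarity and the choices of $e_*$ and $\mathsf s$, the operator $\kK$ is the convolution with a centred probability measure. Subtract from $Z$ its first order Taylor polynomial at $x$, and use \eqref{e:zeta} and $e^{a\sH_n}=1+O_\prec(r^{1/2})$. This gives
\begin{equation}\label{e:K}
\|(\kK-p_\Delta)Z\|_\infty\prec r^{5/2}\|Z''\|_\infty.
\end{equation}
Since $\kK$ commutes with translations, the same bound holds with $\cC^\eta$ norms on both sides.

\emph{Step 2: the martingale increments.} Let $\dD_n=Z_{n+1}-\kK Z_n$, and condition on the first $n$ triples. We have
\[
\phi(\sH_n)=\sX_n+(\sH_n-\sX_n)+\tfrac a2\sX_n^2+O_\prec(r^{3/2}).
\]
By Proposition~\ref{p:flat}, $\sH_n-\sX_n$ is a local function of size $O_\prec(r)$, up to $O_\prec(r^{1+\eta})$. Insert this and \eqref{e:Mexp} into \eqref{e:Z}, and subtract the mean. We find
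\[
\dD_n=(1+aZ_n)\,\sX_n(\cdot-\mathsf s)+\eE_n,
\]
where $\eE_n$ is a centred local function of size $O_\prec(r^{1/2+\eta}\mathsf m_n)$, plus $O_\prec(r^{1+\eta}\mathsf m_n)$.

Let $(\cdot,\cdot)$ be the scalar product of $L^2(\TT)$. Applying \eqref{e:MZ} over spatial intervals of length $\eps^{-\sigma}r$ gains a factor $r^{1/2}$ on the local part. Together with Lemma~\ref{l:L2}, we get, conditionally,
\begin{equation}\label{e:incr}
\|(\eE_n,\psi)\|_p\le r^{1+c}\,\mathsf m_n\|\psi\|_{L^2},\qquad\|(\dD_n,\psi)\|_p\lesssim r\,\mathsf m_n\|\psi\|_{L^2}.
\end{equation}
Moreover,
\begin{equation}\label{e:var}
\EE(\sX_n,\psi)^2=\Delta\big(\|\psi\|_{L^2}^2+o(1)\|\psi\|_{\cC^\eta}^2\big).
\end{equation}
Indeed, by Lemma~\ref{l:L2} we may drop the semigroup from $\sX_n$ and replace the noise by $\xi_\nu$, at relative costs $O(r^\eta)$ and $O(\nu^{-\gamma_0})$. For fixed $\nu$ the covariance has bounded support, and \eqref{e:var} follows from (iii).

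\emph{Step 3: tightness.} Write $Z_n=p_{n\Delta}Z_0+S_n+\mathcal R_n$, where
\[
S_n=\sum_{k\le n-2}p_{(n-k-1)\Delta}\dD_k,\qquad\mathcal R_n=Z_n-p_\Delta Z_{n-1}+\sum_{k\le n-2}(\kK-p_\Delta)p_{(n-k-1)\Delta}Z_k.
\]
By \eqref{e:K}, the $k$th term of the last sum is $O_\prec(r^{1/2}\mathsf m_k/(n-k))$ in $\cC^\eta$. Fix $\eta'\in(\eta,\frac12)$. Burkholder's inequality and \eqref{e:incr} give
\[
\|S_n(x)\|_p^2+\frac{\|S_n(x)-S_n(x')\|_p^2}{|x-x'|^{2\eta'}}\lesssim\sum_{k\le n-2}\Delta\,\big((n-k-1)\Delta\big)^{-\frac12-\eta'}\|\mathsf m_k\|_p^2.
\]
For large $p$, Kolmogorov's criterion and \eqref{e:onestep} show that $\|\mathsf m_n\|_p^2$ is at most a constant times
\[
1+r^c\max_{k<n}\|\mathsf m_k\|_p^2+\sum_{k\le n-2}\Delta\,\big((n-k-1)\Delta\big)^{-\frac12-\eta'}\|\mathsf m_k\|_p^2.
\]
By Gronwall's lemma, $\|\mathsf m_n\|_p\lesssim1$ for $n\Delta\le T+1$. Hence $\max_n\|\mathcal R_n\|_{\cC^\eta}\to0$ in every $L^p$. Burkholder's inequality and the usual $L^2$ bounds on increments of the heat kernel now yield
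\[
\|S_n(x)-S_{n'}(x')\|_p\lesssim|x-x'|^{1/2}+(|n-n'|\Delta)^{1/4}.
\]
As $Z_0$ converges in $\cC^\eta$, the interpolation of $(Z_n)$ is tight in $C([0,T],\cC^\eta)$, with bounded moments.

\emph{Step 4: the limit.} Let $\psi$ be smooth. By \eqref{e:K},
\[
(Z_{n+1}-Z_n,\psi)=\Delta(Z_n,\psi'')+(\dD_n,\psi)+o(\Delta)\,\mathsf m_n.
\]
By \eqref{e:incr} and \eqref{e:var}, the conditional variance of $(\dD_n,\psi)$ is $\Delta\|(1+aZ_n)\psi\|_{L^2}^2+o(\Delta)\mathsf m_n^2$. Let $Z$ be a limit point, and let $a$ now denote $\frac12\bar F''(0)$. Then
\[
(Z_t,\psi)-(Z_0,\psi)-\int_0^t(Z_s,\psi'')\,ds
\]
is a continuous martingale with bracket $\int_0^t\|(1+aZ_s)\psi\|_{L^2}^2ds$.

We conclude with two classical facts. A continuous solution to this martingale problem with bounded moments has the law of the It\^o solution to $\d_tZ=\d_x^2Z+(1+aZ)\dot W$ (\cite{KS,BG}). The process $1+aZ$ solves the multiplicative heat equation started from $e^{af}$, and is therefore almost surely positive everywhere (\cite{Mu}). So we may apply $\phi^{-1}$ and pass to the limit.
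\end{proof}

\subsection{The initial layer and the end of the proof}\label{s:end}

The initial slope may exceed the truncation level. We therefore begin with the untruncated function $h(t,x)=\widetilde h(t,x-\delta vt)$. For a function $k$ on $\TT_\eps$, we call $\delta k(\cdot/\eps)$ its \emph{rescaling}. Its $\eta$-H\"older seminorm is $[k]_\eta/A$.

\begin{lem}\label{l:layer}
There is an integer $t_0\le\eps^{-1+c}$ with $At_0^{(\eta-1)/2}\le\eps^c$, such that the following holds with overwhelming probability. The solution exists on $[0,2t_0]$. There, the rescaling of $h(t)-P_th(0)$ is at most $\eps^c$ in $\cC^\eta$. On $[t_0,2t_0]$ we have $|\d_xh|\le2\Lambda_0$.
\end{lem}

\begin{proof}
Let $b_*=1/(2-2\eta)>\frac12$. We may assume $b\ge b_*$, since \eqref{e:b} holds for $b_*$ and increasing $b$ weakens the hypothesis on $f_\eps$. Put $\bar\tau=\eps^{b-1}+\sqrt t$ and $\varpi=A\bar\tau^{\eta-1}$. The hypotheses on $f_\eps$ give $|P_t\d_xh(0)|\lesssim\varpi$.

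The quantities $\delta\bar\tau\varpi^{M-1}$ and $\delta\bar\tau/\varpi$ are monomials in $\bar\tau$, and the second is increasing. The first is at most $\eps^c$ at $t=0$, by \eqref{e:b}. Both equal $\eps^{b_*\eta}$ at $\bar\tau=\eps^{b_*-1}$, where $\varpi=1$. So, if $t_0=\lceil\eps^{2b_*-2-c'}\rceil$ with $c'$ small, then $t_0$ has the two stated properties and
\[
\delta(1+\varpi^M)\le\eps^cA\bar\tau^{\eta-2}\quad\text{on }[0,2t_0].
\]
Write $h=P_th(0)+X+N$, where $N=\delta P\star(F(u)-vu)$. As long as $|\d_xN|\le\varpi$, we have $F(u)-vu\prec1+\varpi^M$. Then \eqref{e:kernel} gives $\d_xN\prec\eps^c\varpi$ and $N\prec\eps^cA\bar\tau^\eta$. By continuity these bounds persist up to time $2t_0$. They imply $[N]_\eta\prec\eps^cA$, and the lemma follows from \eqref{e:free}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t:main}]
From time $t_0$ on, redefine $h$ as the solution to \eqref{e:trunc} started from $h(t_0)$. Start it from $0$ instead if $h(t_0)$ does not exist or has slope larger than $2\Lambda_0$. This is a solution in the sense of Section~\ref{s:average}. Set
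\[
\sh_n(x)=\delta\big(h(t_n,x/\eps)-C_0(t_n-t_0)\big)-ne_*.
\]
Let $\Lambda=|\log\eps|$. We work on the event that $\|\sg_n\|_{\cC^\eta}\le\Lambda/2$ for all $n\le T/\Delta+1$, intersected with the events of overwhelming probability used so far. By Proposition~\ref{p:scheme}, its probability tends to one. We claim that for these $n$,
\begin{equation}\label{e:ind}
\|\sh_n-\sg_n\|_\infty\le(n+1)r^{7/2},\qquad\text{and \eqref{e:hyp} holds at time }t_n.
\end{equation}
For $n=0$ this follows from Lemma~\ref{l:layer} and \eqref{e:data}, if $\kappa$ is small.

Assume \eqref{e:ind} for $n$, and apply Propositions~\ref{p:flat} and~\ref{p:general} on the block $[t_n,t_n+4R^2]$. They show that \eqref{e:hyp} holds at time $t_n+R^2$, with a larger factor $\eps^{-o(1)}$ that does not depend on $n$. They also give
\begin{equation}\label{e:small}
w\prec\delta/r\ \text{ on }[t_n+R^2,t_n+4R^2],\qquad\sh_{n+1}(x)-\sh_{n+1}(x')\prec|x-x'|^{1/2}+|x-x'|/r.
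\end{equation}
The same propositions, applied on the block $[t_n+R^2,t_{n+1}]$, yield
\[
\delta\big(h(t_{n+1})-h(t_n+R^2)-4C_0\nu_*^2\big)\prec(\eps\nu_*)^\eta\le r^4.
\]
With Proposition~\ref{p:step}, we see that $\sh_{n+1}$ is obtained from $\sh_n$ by the map in \eqref{e:scheme}, up to $O_\prec(r^4)$. That map does not increase uniform distances. This proves the first part of \eqref{e:ind} for $n+1$, and in particular $\|\sh_{n+1}-\sg_{n+1}\|_\infty\lesssim r^{3/2}$.

At distances $|x-x'|\ge r^2$, the $\eta$-H\"older quotients of $\sh_{n+1}$ and $\sg_{n+1}$ therefore differ by $O(r^{1/2})$. At distances below $r^2$, those of $\sh_{n+1}$ are $O_\prec(r^{1-2\eta})$ by \eqref{e:small}. Also $|\d_xh(t_{n+1})|\le2\Lambda_0\le A$. So \eqref{e:hyp} holds at time $t_{n+1}$, and \eqref{e:ind} is proved.

The truncation is never active. Indeed, on $[t_0,2t_0]$ this follows from Lemma~\ref{l:layer} and uniqueness. On $[2t_0,t_0+R^2]$, Propositions~\ref{p:flat} and~\ref{p:general} give $w\prec At_0^{(\eta-1)/2}\le\eps^c$. At later times we have \eqref{e:small}. Hence $|\d_xh|\le2\Lambda_0$, and $h(t,x)=\widetilde h(t,x-\delta vt)$ up to time $T/\eps^2$.

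On a compact subset of $\cC^\eta$, the H\"older quotients tend to zero uniformly at small distances. So the comparison above and Proposition~\ref{p:scheme} show that $\max_n\|\sh_n-\sg_n\|_{\cC^\eta}\to0$ in probability, the case $n=0$ being covered by Lemma~\ref{l:layer}. For $t\in[t_n,t_{n+1}]$, the rescaling of
\[
h(t)-P_{t-t_n}h(t_n)-C_0(t-t_n)
\]
is $O_\prec(r^c)$ in $\cC^\eta$, by Propositions~\ref{p:flat} and~\ref{p:general}. For $t\le t_0$ we have Lemma~\ref{l:layer}. Finally, the rescaled operators $P_t$ with $t\le2R^2$, and translations by $o(1)$, tend to the identity uniformly on compact subsets of $\cC^\eta$. Theorem~\ref{t:main} thus follows from Proposition~\ref{p:scheme}, with
\[
v_\eps=\eps^{-1/2}v+\mathsf s/\Delta,\qquad C_\eps=\eps^{-3/2}C_0+e_*/\Delta.
\]
These constants have the stated asymptotics, because $\mathsf s/\Delta\prec r^{-1/2}$ and $e_*/\Delta\prec r^{-1}$. The initial offset $\eps^2t_0C_\eps$ tends to zero. In the symmetric case $v=\mathsf s=0$.
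\end{proof}

\end{document}
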